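\documentclass[reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The sharp noise threshold for anomalous scalar dissipation\\
in stochastic Navier--Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
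\maketitle

\begin{abstract}
We consider particles and passive scalars carried by the two-dimensional
Navier--Stokes equations with fixed viscosity and additive noise
$(-\Delta)^{\mu/2}\xi$, where $\xi$ is space-time white noise and $\mu<1/3$.
For $\mu>0$, we prove anomalous dissipation of every nonconstant continuous
scalar, anomalous regularisation, and spontaneous stochasticity of particles.
For $\mu\le0$, there is no anomalous dissipation, and the velocity has a unique
flow of homeomorphisms, although for $\mu=0$ it is only a distribution. The same
dichotomy holds in any dimension, for fractional viscosity, and for
time-correlated Gaussian ensembles, including H\"older continuous ones. The
proof slices the kernel through which a particle feels the noise, and evaluates
each slice at its own shifted base point.
\end{abstract}

\section{Set-up and earlier work}

On the torus $\T^d=(\R/2\pi\Z)^d$, $d\ge2$, consider the equation
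\begin{equation}\label{eq:NS}
 du=-\Lambda^z u\,dt-\lambda\,\Pi\dv(u\otimes u)\,dt+\Lambda^\mu\Pi\,dW\;.
\end{equation}
Here $\Lambda=(-\Delta)^{1/2}$, $z\in(1,2]$ and $\lambda,\mu\in\R$. The operator
$\Pi$ projects on divergence-free fields of mean zero, and has symbol
$\Pi_k=I-k\otimes k/|k|^2$. The cylindrical Wiener process $W$ has Fourier
coefficients of unit variance at time $1$. For $z=2$ and $\lambda=1$, this is the
Navier--Stokes equation. For $\lambda=0$, it defines a self-similar Gaussian
ensemble with positive correlation times.

A passive scalar with diffusivity $\kappa\in(0,1]$ solves
\begin{equation}\label{eq:scalar}
 \partial_t\theta^\kappa+u\cdot\nabla\theta^\kappa=\kappa\Delta\theta^\kappa\;,
 \qquad \theta^\kappa_{t=0}=\theta_0\;.
\end{equation}
Its dissipation is
\begin{equation}
 \cD_\kappa(t)=2\kappa\int_0^t\|\nabla\theta^\kappa_s\|_{L^2}^2\,ds
 =\|\theta_0\|_{L^2}^2-\|\theta^\kappa_t\|_{L^2}^2\;.
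\end{equation}
One speaks of \emph{anomalous dissipation} if $\cD_\kappa$ does not vanish as
$\kappa\to0$, and of \emph{spontaneous stochasticity} if diffusing particles
stay random in this limit. It is a basic problem in turbulence to establish these
phenomena for a velocity produced by a fluid equation with generic forcing. The
closest results known to us are the following.
\begin{enumerate}
\item In Kraichnan's model, the velocity is Gaussian and white in time. Both
phenomena occur when its spatial regularity is below one~\cite{BGK,LJR,Rowan},
and so does anomalous regularisation of the scalar~\cite{GGM,DGP}. The proofs use
closed equations for two-point functions, which are lost once the velocity has
memory.
\item For Gaussian ensembles with memory, scaling arguments in~\cite{CGHKV}
predict Kraichnan behaviour at small scales when correlation times are shorter
than turnover times. The rigorous links in~\cite{Fannjiang,FP} concern limits in
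which a parameter speeds up the velocity. For time-independent random fields of
slightly negative regularity, anomalous regularisation is proved in~\cite{ABK}.
\item Anomalous dissipation is known for velocities designed for the
purpose~\cite{DEIJ,CCS,AV}. These include weak Euler flows~\cite{BSW}, and
Navier--Stokes flows whose random forcing moves to infinite frequency at a
prescribed time~\cite{HPZZ}.
\item For the Navier--Stokes equations with stationary additive noise,
Lagrangian results such as~\cite{BBPS} require a differentiable velocity. With
space-time white noise and $d=2$, the velocity was constructed in~\cite{DPD,HR}.
It is not a function, and we know of no construction of its flow.
\end{enumerate}

We solve the problem for~\eqref{eq:NS}, and locate the threshold exactly. The
relevant exponents are
\begin{equation}
 \zeta=2z-d-2\mu\;,\qquad a=\tfrac12(z-\zeta)\;.
\end{equation}
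At frequency $N$, the velocity has size $N^a$ and correlation time $N^{-z}$. Its
time integrals thus have spatial regularity just below $\zeta/2$. We assume
throughout that
\begin{equation}\label{eq:hyp}
 \zeta>\tfrac13(z+2)\;,\qquad\text{that is,}\qquad 3a<z-1\;.
\end{equation}
In particular $\zeta>1$. For $d=z=2$, we have $\zeta=2-2\mu$,
and~\eqref{eq:hyp} reads $\mu<1/3$.

\section{Results}

We write $\|\cdot\|_s$ for the norm of $\cC^s=B^s_{\infty,\infty}$, and $|x-y|$
for the distance on $\T^d$. Fix exponents
\begin{equation}
 \max(a,0)<\alpha<\tfrac13(z-1)\;,\qquad \alpha<\beta<z-1-2\alpha\;.
\end{equation}
Let $X$ solve~\eqref{eq:NS} with $\lambda=0$, either in the stationary state or
from $X_0=0$. We start~\eqref{eq:NS} from $u_0=X_0+v_0$, where $v_0$ is smooth,
deterministic, divergence-free and of mean zero, and we set $v=u-X$. A
superscript $\eps$ indicates that the noise and $X_0$ are multiplied by
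$\chi(\eps\Lambda)$. Here $\chi:\R_+\to[0,1]$ is continuous and compactly
supported, with $\chi(0)=1$. For $M\ge1$, let
\begin{equation}
 \tau_M=M\wedge\inf\{t\ge0:\|u_t\|_{-\alpha}+\|v_t\|_\beta\ge M\}\;,
\end{equation}
and define $\tau_M^\eps$ likewise. The method of~\cite{DPD} gives the following
facts, see Appendix~\ref{app:local}.

\begin{prop}\label{prop:local}
There is an adapted solution $u=X+v$, independent of $\chi$, on a maximal
interval $[0,T_*)$, with $\tau_M<T_*$ and $\tau_M\uparrow T_*>0$. For each $M$,
the pair $(X^\eps,v^\eps)$ converges to $(X,v)$ in probability in
$C([0,\tau_M];\cC^{-\alpha}\times\cC^\beta)$.

For fixed $\kappa>0$ and $\theta_0\in L^2$, the solutions of~\eqref{eq:scalar}
with velocity $u^\eps$ converge in probability in $C([0,\tau_M];L^2)$. Given
$u^\eps$, the law at time $t$ of the diffusion with generator
$u^\eps\cdot\nabla+\kappa\Delta$ started at $x$ converges weakly, in probability,
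to a limit $\fp_t^\kappa(x,\cdot)$.
\end{prop}

One has $T_*=\infty$ if $\lambda=0$, and also if $d=z=2$ and $\mu=0$~\cite{HR}.
Our main result concerns noise above the threshold.

\begin{theorem}\label{thm:rough}
Assume $\zeta<2$, and let $M\ge1$.
\begin{enumerate}
\item For $0<s<1-\zeta/2$, there is a constant $C$ such that for all
$\theta_0\in L^2$,
\begin{equation}\label{eq:reg}
 \sup_{\kappa\in(0,1]}\E\int_0^{\tau_M}\|\theta^\kappa_t\|_{H^s}^2\,dt
 \le C\|\theta_0\|_{L^2}^2\;.
\end{equation}
\item Let $\theta_0\in L^2$ have infinite essential range, as is the case for any
nonconstant continuous function. Then for every $t>0$,
\begin{equation}\label{eq:anomaly}
 \lim_{c\to0}\ \sup_{\kappa\in(0,1]}
 \Prob\bigl(\cD_\kappa(t\wedge T_*)\le c\bigr)=0\;.
\end{equation}
\item For $0<q<2-\zeta$,
\begin{equation}\label{eq:spont}
 \sup_{\kappa\in(0,1]}\ \sup_{x,x'}\ \E\int_0^{\tau_M}\!\!\iint
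 \frac{\fp^\kappa_t(x,dy)\,\fp^\kappa_t(x',dy')}{|y-y'|^q}\,dt<\infty\;.
\end{equation}
If moreover $\zeta>z$, then $u$ is continuous. For each $x$, almost surely, the
equation $\dot Y=u_t(Y)$, $Y_0=x$, then has more than one solution on every
interval $[0,t]$ with $0<t<T_*$.
\end{enumerate}
\end{theorem}

For the converse, we need trajectories of a velocity that may be a distribution.
If $\zeta\ge2$, we will see that $U_{s,t}=\int_s^tu_r\,dr$ is a H\"older
continuous function of $x$. We call $Y$ a \emph{trajectory} if, on each compact
subinterval of its domain, there are $C,\delta_0>0$ such that
\begin{equation}\label{eq:traj}
 |Y_t-Y_s-U_{s,t}(Y_s)|\le C|t-s|^{1+\delta_0}\qquad\text{for } s\le t\;.
\end{equation}
No adaptedness is required. If $u$ is H\"older continuous in space, these are the
classical solutions.

\begin{theorem}\label{thm:smooth}
Assume $\zeta\ge2$, and let $M\ge1$.
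\begin{enumerate}
\item For every $\theta_0\in L^2$, one has $\E\,\cD_\kappa(\tau_M)\to0$ as
$\kappa\to0$.
\item Almost surely, exactly one trajectory passes through each point of
$[0,T_*)\times\T^d$. The trajectories form a continuous flow $\Phi_{s,t}$ of
volume-preserving homeomorphisms. The flows of $u^\eps$ converge to $\Phi$ in
probability, uniformly on $[0,\tau_M]^2\times\T^d$.
\end{enumerate}
\end{theorem}

\begin{remark}
For the two-dimensional Navier--Stokes equations, space-time white noise is thus
the roughest noise in the family that produces no anomaly. For $z<\zeta<2$, the
velocity is H\"older continuous in space with any exponent below $(\zeta-z)/2$,
so that exponents up to $1/2$ occur. For $\lambda=0$, the theorems confirm the
threshold expected from~\cite{CGHKV}, in the range $z\in(1,2]$
and~\eqref{eq:hyp}. We do not treat the inviscid limit, nor the Kolmogorov
scaling $z=2/3$.
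\end{remark}

Our setting has a parallel in work of Berglund and Kuehn~\cite{BK}. They
study an ODE coupled to a singular SPDE, and insert Duhamel's formula for the
SPDE into the ODE. The resulting kernel is a time integral of heat kernels. They
cut it into time slices, attach a separate symbol to each slice, and estimate it
at a shifted base point. A particle position is also an ODE variable coupled to
an SPDE, and, following them, we view it as feeling the noise through such a
kernel. Our slices resemble theirs, but the shifts
follow the particle, and so depend on the solution.

In Section~\ref{sec:alt}, we sum the shifted slices into a change of variables.
It turns the particle equation into an It\^o equation, whose noise is of
Kraichnan type and whose drift is of lower order. This change of variables is a
projection along the noise-free dynamics, as in~\cite{Katz}, and is related to
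perturbed test functions~\cite{PSV}. The two theorems are then deduced in
Sections~\ref{sec:rough} and~\ref{sec:smooth}.

\section{An It\^o equation for the particle}\label{sec:alt}

We work with $\eps\in(0,1]$, and usually omit it from the notation. Constants
may depend on $M$ and on the fixed exponents, but not on $\eps$ or on
$\kappa\in[0,1]$. We write $\tau=\tau_M^\eps$. By Proposition~\ref{prop:local},
$\Prob(\tau^\eps_{M+1}\ge\tau_M)\to1$. Bounds that are uniform in small $\eps$
therefore pass to the limit by Fatou's lemma.

The regularised noise is a finite sum $\sum_je_j\,dW^j$, where the $W^j$ are
independent Brownian motions and the $e_j$ are eigenfunctions of $\Lambda$. Let
$\eta=\sum_jg_je_j$, with auxiliary independent standard Gaussians $g_j$. We
write $\E_\eta$ and $\|\cdot\|_\eta$ for the expectation and the $L^2$ norm in
these variables. Set
\begin{equation}
 \gamma=z-1-\alpha\in(0,1)\;,\qquad \zeta_*=\zeta\wedge2\;,\qquad
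 m=z-\zeta_*/2\ge z-1\;.
\end{equation}
By~\eqref{eq:hyp}, we can fix $\delta>0$ such that
\begin{equation}\label{eq:delta}
 4\delta<\gamma\;,\qquad m+4\delta+\alpha<z\;,\qquad 2m+2\delta-\gamma<z\;.
\end{equation}
The Littlewood--Paley block of $\eta$ at frequency $N$ has variance
$O(N^{2m})$. Hence $\E_\eta\|\eta\|_{-m-\delta}^2\lesssim1$.

\subsection{Slicing the kernel}

Let $P_r=e^{-r\Lambda^z}$. If $\lambda=0$, then $\int u\,dt$ depends on the noise
through $\int P_r\,dr$. We regard each $r$ as one slice of this kernel, with
length scale $\ell=r^{1/z}$. For a family $(f^r)_{0<r\le h}$, where $h\le1$, put
\begin{equation}
 |f|_{[n]}=\max_{0\le k\le3}\ \sup_{0<r\le h}\ \ell^{\,n+k}\|\nabla^kf^r\|_\infty\;.
\end{equation}
For general $\lambda$, let $w^r$ be the solution at time $r$ of~\eqref{eq:NS}
\emph{without noise}, started from $w$. We write $D$ for derivatives in $w$, and
set $f^r=Dw^r[f]$. All these fields are divergence-free and of mean zero.

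\begin{lemma}\label{lem:slices}
There is $h_0=h_0(M)$ such that for $h\le h_0$ and smooth $w$ with
$\|w\|_{-\alpha}\le2M$, the solution $w^r$ exists on $[0,h]$. Uniformly in $h$,
\begin{gather}
 |w^\cdot|_{[\alpha]}\lesssim1\;,\qquad
 |f^\cdot|_{[n]}+|f^\cdot-P_\cdot f|_{[n-\gamma]}\lesssim\|f\|_{-n}
 \quad\text{for each } n\in(0,z-\alpha)\;,\label{eq:first}\\
 \bigl|\E_\eta D^2w^\cdot[\eta,\eta]\bigr|_{[n_2]}\lesssim1\;,
 \qquad\text{where } n_2=2m+2\delta-\gamma+1-z\;.\label{eq:second}
\end{gather}
\end{lemma}

The proof is in Appendix~\ref{app:slices}.

\subsection{Shifting the base points}

Let $B$ be an auxiliary Brownian motion with generator $\kappa\Delta$, and let
\begin{equation}
 \varphi_{r,r'}(x)=x+B_{r'}-B_r+\int_r^{r'}w^s(\varphi_{r,s}(x))\,ds\;.
\end{equation}
For $h<h_0$, we define the change of variables
\begin{equation}
 \Psi(x)=\Psi[w](x)=\E_B\,\varphi_{0,h}(x)\;.
\end{equation}
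This is the mean position that a particle would reach after time $h$, if the
forcing were switched off. Note that $\Psi(x)-x$ is periodic. The response of
$\Psi$ to the noise is
\begin{equation}\label{eq:Sigma}
 \Sigma=D\Psi[\eta]
 =\E_B\int_0^h(\nabla\varphi_{r,h}\,\eta^r)\circ\varphi_{0,r}\,dr\;.
\end{equation}
Thus slice $r$ is evaluated at the shifted point $\varphi_{0,r}(x)$, with a
coefficient that is smooth on its own scale. We compare $\Sigma$ with its value
$Z$ at $w=0$, and introduce a drift $b$:
\begin{equation}
 Z=\int_0^he^{\kappa r\Delta}P_r\eta\,dr\;,\qquad
 b=\E_B\,w^h\circ\varphi_{0,h}+\tfrac12\E_\eta D^2\Psi[\eta,\eta]\;.
\end{equation}
Write $f_{xy}=f(x)-f(y)$. Let $\rho(r)=r^{\zeta/2}$ if $\zeta<2$, and
$\rho(r)=r\sqrt{\log(e+1/r)}$ if $\zeta\ge2$. Finally, set
\begin{equation}
 \sigma=1\wedge(\zeta_*-1+\delta)\;,\qquad \sigma'=1\wedge(\zeta_*/2+\delta)\;.
\end{equation}
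The following estimate, proved in Appendix~\ref{app:normal}, is the core of the
argument.

\begin{prop}\label{prop:normal}
There is $C_0=C_0(d,\zeta)$ with the following property. For $M\ge1$ and
$\omega\in(0,\frac12]$, there are $h$ and $C$ such that for all smooth $w$ with
$\|w\|_{-\alpha}\le M$,
\begin{gather}
 \|\nabla\Psi-I\|_\infty\le\omega\;,\qquad |b_{xy}|\le C|x-y|^\sigma\;,\qquad
 \|Z_{xy}\|_\eta\le C_0\,\rho(|x-y|)\;,\label{eq:drift}\\
 \|\Sigma_{xy}-Z_{xy}\|_\eta\le C_0\,\omega\,\rho(|x-y|)+C|x-y|^{\sigma'}\;.
 \label{eq:noise}
\end{gather}
\end{prop}

Power counting alone only gives $b$ a regularity just below $\zeta_*-1$, which
would be useless. The gain comes from incompressibility.

\subsection{Two-point identities}

We now take $w=u_t$, and write $\Psi_t$, $\Sigma_t$, $b_t$. The Markov property
of $(w^r,\varphi_{0,r})$ gives
$\Psi^{(h+r)}[w]=\E_B\Psi^{(h)}[w^r]\circ\varphi_{0,r}$, where the superscript is
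the time horizon. Differentiating at $r=0$, we get
\begin{equation}\label{eq:cancel}
 D\Psi\bigl[-\Lambda^zw-\lambda\Pi\dv(w\otimes w)\bigr]
 +w\cdot\nabla\Psi+\kappa\Delta\Psi=\E_B\,w^h\circ\varphi_{0,h}\;.
\end{equation}
Since $\eps>0$, the process $u$ is a semimartingale in every $H^k$ up to time
$\tau$. For large $k$, the map $(w,x)\mapsto\Psi[w](x)$ is $C^3$ on
$\{w\in H^k:\|w\|_{-\alpha}<2M\}\times\R^d$, by smooth dependence of classical
solutions on their data. It\^o's formula and~\eqref{eq:cancel} therefore yield
\begin{equation}\label{eq:ito}
 d\Psi_t+(u_t\cdot\nabla\Psi_t+\kappa\Delta\Psi_t)\,dt
 =b_t\,dt+\sum_jD\Psi[e_j]\,dW^j\;.
\end{equation}

Let $F(t,R)$ be smooth, and even and periodic in $R$. Put
$\tilde R=\Psi_t(x)-\Psi_t(y)$ and $\bF_t(x,y)=F(t,\tilde R)$. By
\eqref{eq:drift}, the distance from $\tilde R$ to $2\pi\Z^d$ is comparable to
$|x-y|$. Define
\begin{align}
 \cG F&=\partial_tF+\nabla F\cdot b_{xy}+\tfrac12\nabla^2F:A\;,\\
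 A&=\E_\eta[\Sigma_{xy}\otimes\Sigma_{xy}]
 +2\kappa\bigl(\nabla\Psi\nabla\Psi^T(x)+\nabla\Psi\nabla\Psi^T(y)\bigr)\;,
\end{align}
with $F$ evaluated at $(t,\tilde R)$.

\begin{lemma}\label{lem:mart}
Fix $t_1\ge0$ and work on $\{\tau>t_1\}$. Let $Y,Y'$ be diffusions with generator
$u\cdot\nabla+\kappa\Delta$, driven by independent Brownian motions. Let $\theta$
solve~\eqref{eq:scalar} from a smooth datum that is known at time $t_1$ and
bounded by a constant. Put $\Theta=(\theta_{xy})^2$. Then the processes
\begin{gather}
 \bF_t(Y_t,Y'_t)-\int_{t_1}^t\cG F(Y_s,Y'_s)\,ds\;,\label{eq:lag}\\
 \iint\Theta_t\bF_t\,dx\,dy-\int_{t_1}^t\!\iint
 \bigl[\Theta_s\,\cG F-4\kappa|\nabla\theta_s(x)|^2\,\bF_s\bigr]dx\,dy\,ds\;,
 \label{eq:eul}
\end{gather}
stopped at $\tau$, are martingales.
\end{lemma}

\begin{proof}
Let $\mathcal U=u(x)\cdot\nabla_x+u(y)\cdot\nabla_y$. By~\eqref{eq:ito},
\[
 d\bF+(\mathcal U+\kappa\Delta_{x,y})\bF\,dt=\cG F\,dt
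 +\nabla F\cdot\sum_jD\Psi[e_j]_{xy}\,dW^j\;.
\]
This gives~\eqref{eq:lag}. For~\eqref{eq:eul}, combine it with
\[
 \partial_t\Theta+\mathcal U\Theta=\kappa\Delta_{x,y}\Theta
 -2\kappa\bigl(|\nabla\theta(x)|^2+|\nabla\theta(y)|^2\bigr)\;,
\]
and integrate by parts, using $\dv u=0$ and the symmetry of $\bF$. All stochastic
integrands are bounded, by Proposition~\ref{prop:normal} and the maximum
principle.
\end{proof}

\section{Noise above the threshold}\label{sec:rough}

Assume $\zeta<2$ and $0<\eps\le\kappa\le1$. As in the Kraichnan
model~\cite{BGK,LJR}, we test with powers of the separation. Choose lifts such
that $R=x-y$ realises the distance on the torus. Let $e=\tilde R/|\tilde R|$, or
any unit vector if $x=y$. The next lemma is proved in Appendix~\ref{app:positive}.

\begin{lemma}\label{lem:positive}
Assume $p>0$ or $p<-(d-2+\zeta)$. There are $\omega,c,r_0>0$ such that, with $h$
as in Proposition~\ref{prop:normal}, for $\|w\|_{-\alpha}\le M$ and $|R|\le r_0$,
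\begin{equation}
 p\bigl[\tr A+(p-2)\,e\cdot Ae+2\tilde R\cdot b_{xy}\bigr]
 \ge c\,(|R|^\zeta+\kappa)\;.
\end{equation}
\end{lemma}

Let $F_\varrho$ be the periodisation of $(|R|^2+\varrho^2)^{p/2}$ times a smooth
radial cut-off, which equals one near $0$ and is supported in the unit ball. For
small $|R|$,
\begin{equation}\label{eq:GF}
 \cG F_\varrho=\frac p2(|\tilde R|^2+\varrho^2)^{\frac p2-1}
 \Bigl[\tr A+(p-2)\frac{|\tilde R|^2}{|\tilde R|^2+\varrho^2}\,e\cdot Ae
 +2\tilde R\cdot b_{xy}\Bigr]\;.
\end{equation}
Away from $R=0$, the function $\cG F_\varrho$ is bounded uniformly in
$\varrho\le1$.

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
\emph{Part 1.} Take $p=2-\zeta-d-2s$, so that $-d<p<-(d-2+\zeta)$. By density, we
may assume that $\theta_0$ is smooth. For fixed $\kappa$, the norm
$\|\nabla\theta_t\|_\infty$ is bounded by a constant up to time $\tau$, see
Appendix~\ref{app:local}. Hence $\Theta|\cG F_\varrho|\le C_{\kappa,\theta_0}|R|^p$,
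which is integrable. We can thus take expectations in~\eqref{eq:eul} and let
$\varrho\to0$.

Lemma~\ref{lem:positive} gives $\cG F_0\ge c|R|^{-d-2s}-C$. Since $p>-d$, we also
have $0\le\int\bF_t(x,y)\,dy\le C$. It follows that
\[
 c\,\E\int_0^\tau\!\!\iint\frac{\Theta_t}{|x-y|^{d+2s}}\,dx\,dy\,dt
 \le C\,\E\Bigl[\int_0^\tau\|\theta_t\|_{L^2}^2\,dt+\|\theta_\tau\|_{L^2}^2
 +\cD_\kappa(\tau)\Bigr]\le C\|\theta_0\|_{L^2}^2\;.
\]
The double integral is equivalent to the square of the $H^s$ seminorm. This
proves~\eqref{eq:reg}.

\emph{Part 2.} Let $S_t$ be the solution operator of~\eqref{eq:scalar}. It is a
Markov operator that preserves Lebesgue measure. The dissipation of a datum $f$
is the integrated variance $\int[S_t(f^2)-(S_tf)^2]\,dx$, as in~\cite{DE}.
Consequently, for Lipschitz $g$, the dissipation of $g\circ\theta_0$ is at most
$\mathrm{Lip}(g)^2\cD_\kappa(t)$.

Given $n$, take Lipschitz bumps $g_1,\dots,g_n$ with disjoint supports, centred
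at $n$ points of the essential range of $\theta_0$. Normalise them so that the
$f_i=g_i\circ\theta_0$ are orthonormal, and let
$c_n=\frac12\min_i\mathrm{Lip}(g_i)^{-2}$. For $t'\le t$, consider the event
\[
 \mathcal E=\{\tau_M\ge t',\ \cD_\kappa(t')\le c_n\}\;.
\]
On $\mathcal E$, we have $\|S_rf_i\|_{L^2}^2\ge\frac12$ for all $i$ and all
$r\le t'$.

Let $\pi_K$ be the projection on frequencies $|k|\le K$. Since $S_r$ is a
contraction, Bessel's inequality gives $\sum_i\|\pi_KS_rf_i\|_{L^2}^2\le CK^d$.
We bound the remaining frequencies by~\eqref{eq:reg} and average over $i$. The
result is
\[
 \frac{t'}2\,\Prob(\mathcal E)\le\frac{Ct'K^d}{n}+CK^{-2s}\;.
\]
Choose first $M$ and $t'$ so that $\Prob(\tau_M<t')$ is small, then $K$, and then
$n$. None of these choices involves $\kappa$, and~\eqref{eq:anomaly} follows.

\emph{Part 3.} Take $p=2-\zeta-q\in(0,1)$. As $p<2$ and $A\ge0$, replacing the
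fraction inside the bracket of~\eqref{eq:GF} by $1$ decreases the bracket. Hence
\[
 \cG F_\varrho\ge c\,(|R|^2+\varrho^2)^{\frac p2-1}(|R|^\zeta+\kappa)-C\;.
\]
The functions $F_\varrho$ are uniformly bounded. Taking expectations
in~\eqref{eq:lag} and letting $\varrho\downarrow0$ gives
$\E\int_0^\tau|Y_t-Y_t'|^{-q}\,dt\le C$ for all starting points. This
yields~\eqref{eq:spont} as $\eps\to0$.

If $\zeta>z$, then $a<0$, so $X$ and $u$ are continuous. Suppose that the ODE has
only one solution from $x$ on $[0,t]$, with $0<t\le\tau_M$. By the
Arzel\`a--Ascoli theorem, $\fp^\kappa_s(x,\cdot)$ then tends to a Dirac mass for
every $s\le t$. The integral in~\eqref{eq:spont} with $x'=x$ thus diverges as
$\kappa\to0$. By Fatou's lemma, this has probability zero.
\end{proof}

\section{Noise at or below the threshold}\label{sec:smooth}

Assume $\zeta\ge2$, so that $\sigma=\sigma'=1$, and fix $\omega=\frac12$. As for
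log-Lipschitz stochastic flows~\cite{Malliavin,FZ}, we absorb a logarithm by
letting an exponent vary in time. For $\varrho\in(0,1]$ with $\varrho\ge\kappa$,
let
\[
 N(R)=\frac1{3(d+1)}\Bigl(\varrho+\sum_{i=1}^d\sin^2(R_i/2)\Bigr)\le\frac13\;.
\]
Then $N(\tilde R)\asymp|x-y|^2+\varrho$, $|\nabla N|\lesssim N^{1/2}$ and
$|\nabla^2N|\lesssim1$. Proposition~\ref{prop:normal} gives
$|b_{xy}|\lesssim N^{1/2}$ and $\tr A\lesssim N|\log N|$. For constant $p$, we
therefore have $\cG N^p\le C(1+p^2)N^p|\log N|$. Given $p_0\in\R$, we can thus
choose $L=L(p_0,M)$ such that
\begin{equation}\label{eq:super}
 \cG\bigl(N^{p_0+L(t-t_1)}\bigr)\le0
 \qquad\text{for } 0\le t-t_1\le t_0:=\frac1{4L}\;.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}, Part 1]
Take $\varrho=\kappa$ and $p_0=-(d+1)/2$. The exponent in~\eqref{eq:super} then
stays below $-d/2-1/4$. Note that
\[
 \int N^{-\frac d2-\frac14}\,dR\gtrsim\kappa^{-1/4}\;,\qquad
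 \int(1-\cos k\cdot R)\,N^{-\frac d2-\frac14}\,dR
 \gtrsim(|k|\wedge\kappa^{-1/2})^{1/2}\;.
\]
Let $f$ be a datum as in Lemma~\ref{lem:mart} at time $t_1\wedge\tau$, and let
$f'$ be the corresponding solution at time $(t_1+t_0)\wedge\tau$.
By~\eqref{eq:eul},
\begin{equation}\label{eq:step}
 \kappa^{-1/4}\,\E\bigl[\|f\|_{L^2}^2-\|f'\|_{L^2}^2\bigr]
 +\E\sum_k(|k|\wedge\kappa^{-1/2})^{1/2}|\hat f'_k|^2
 \le C\,\E\|f\|_{H^{1/2}}^2\;.
\end{equation}
Put
\[
 \mathsf e_n(K)=\limsup_{\kappa\to0}\ \sup_\eps\
 \E\|(1-\pi_K)\theta_{nt_0\wedge\tau}\|_{L^2}^2\;.
\]
Apply~\eqref{eq:step} to $f=\pi_K\theta_{nt_0\wedge\tau}$, and the energy identity
to the remaining frequencies. This gives
\[
 \mathsf e_{n+1}(K')\le2\,\mathsf e_n(K)+CK(K')^{-1/2}\|\theta_0\|_{L^2}^2\;.
\]
It also shows that, as $\kappa\to0$, the expected dissipation during step $n$ has
upper limit at most $2\,\mathsf e_n(K)$, uniformly in $\eps$. By induction,
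$\mathsf e_n(K)\to0$ as $K\to\infty$, for every $n$. Finitely many steps cover
$[0,M]$, which proves the claim.
\end{proof}

For Part 2, we take $\kappa=0$. Let $\Phi^\eps_{s,t}$ be the flow of $u^\eps$,
stopped at $\tau^\eps_{M+1}$.

\begin{lemma}\label{lem:holder}
For $\delta_1\in(0,1)$, let $H^\eps_{s,t}$ be the sum of the
$(1-\delta_1)$-H\"older constants of $\Phi^\eps_{s,t}$ and of its inverse. There
are $t_0,C>0$ such that $\E H^\eps_{s,t}\le C$ for all $\eps$ and
$0\le t-s\le t_0$.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi^\eps_{s,t}$, and let $n$ be large. We use~\eqref{eq:lag}
and~\eqref{eq:super} with $p_0=n/2-1$ and with $p_0=-n/2$. Letting $\varrho\to0$,
we find
\[
 \E|\Phi(x)-\Phi(y)|^n\lesssim|x-y|^{n-2}\;,\qquad
 \E|\Phi(x)-\Phi(y)|^{-(n-2)}\lesssim|x-y|^{-n}\;.
\]
Since $\Phi$ preserves volume, a change of variables in the second bound shows
that, for both signs,
\[
 \E\iint\frac{|\Phi^{\pm1}(x)-\Phi^{\pm1}(y)|^n}{|x-y|^{n-2}}\,dx\,dy\lesssim1\;.
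\]
The fractional Sobolev embedding, applied to the functions $e^{i\Phi_j^{\pm1}}$,
gives the H\"older exponent $1-(2d+2)/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}, Part 2]
\emph{Existence.} Here $a\le0$. The block of $\int_s^tX_r\,dr$ at frequency $2^j$
thus has variance $O(|t-s|^2\wedge|t-s|2^{-jz})$. Let
$\beta_0=\beta\wedge\frac13<z-1$. We can choose $\nu<1-\beta_0/z$ such that
$\nu(1+\beta_0)>1$. Kolmogorov's criterion for $X$, and
Proposition~\ref{prop:local} for $v$, show that $U^\eps\to U$ in probability in
$C^\nu([0,\tau_M];\cC^{\beta_0})$.

Let $Y$ be a classical trajectory of $u^\eps$. The sewing lemma, applied as
in~\cite{CG} to $U^\eps_{s,t}(Y_s)$, gives
\[
 |Y_t-Y_s-U^\eps_{s,t}(Y_s)|\lesssim\|U^\eps\|_{C^\nu\cC^{\beta_0}}
 [Y]_{C^\nu}^{\beta_0}\,|t-s|^{\nu(1+\beta_0)}\;.
\]
As $\beta_0<1$, this bounds $[Y]_{C^\nu}$ in terms of the norm of $U^\eps$. Fix a
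sequence $\eps\to0$ along which all convergences are almost sure. The
trajectories of $u^\eps$ are then precompact, and their limits
satisfy~\eqref{eq:traj}. Hence some trajectory passes through every point.

\emph{Uniqueness.} We use the method of~\cite{Davie,Shap}. Fix a rational
$\delta_0\le\nu(1+\beta_0)-1$, and $\delta_1$ with $(1+\delta_0)(1-\delta_1)>1$.
Let $[s,t]$ be an interval with rational ends and length at most $t_0$, and let
$s_0,\dots,s_n$ be its uniform grid. Put
\[
 G_n^\eps=\frac1n\sum_{i=0}^n\bigl(H^\eps_{s_i,t}+H^\eps_{s,s_i}\bigr)\;.
\]
By Lemma~\ref{lem:holder} and Fatou's lemma,
$\liminf_n\liminf_\eps G^\eps_n<\infty$ almost surely. This holds simultaneously
for the countably many choices involved.

Suppose $t\le\tau_M$. Let $Y,Y'$ satisfy~\eqref{eq:traj} with exponent
$\delta_0$ on $[r,t]$, where $r\in[s,t]$ and $Y_r=Y'_r$. Let $s_j$ be the first
grid point in $[r,t]$. Then $|Y_{s_j}-Y'_{s_j}|\le Cn^{-1-\delta_0}$. Moreover,
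for $i\ge j$,
\[
 |Y_{s_{i+1}}-\Phi^\eps_{s_i,s_{i+1}}(Y_{s_i})|\le Cn^{-1-\delta_0}+o(1)
 \qquad\text{as }\eps\to0\;,
\]
and likewise for $Y'$. Telescoping the sequences $\Phi^\eps_{s_i,t}(Y_{s_i})$ and
$\Phi^\eps_{s_i,t}(Y'_{s_i})$, we obtain
\[
 |Y_t-Y'_t|\le3n\,G^\eps_n\bigl(Cn^{-1-\delta_0}+o(1)\bigr)^{1-\delta_1}\;.
\]
Taking lower limits in $\eps$ and then in $n$ gives $Y_t=Y'_t$. This proves
forward uniqueness. Trajectories are $\nu$-H\"older, so $U_{s,t}(Y_s)$ may be
replaced by $U_{s,t}(Y_t)$ in~\eqref{eq:traj}. The same argument with the inverse
maps therefore gives backward uniqueness.

\emph{The flow.} Uniqueness in both time directions gives the flow property and
bijectivity. If $(s_\eps,x_\eps)\to(s,x)$, then the trajectory of $u^\eps$
through $(s_\eps,x_\eps)$ converges to that of $u$ through $(s,x)$, by
compactness and uniqueness. Hence $\Phi^\eps\to\Phi$ uniformly along the chosen
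sequence, and $\Phi$ is continuous and preserves volume. Every sequence
$\eps\to0$ has such a subsequence, so the convergence holds in probability.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:local}}\label{app:local}

The Fourier modes of $X$ have covariance $O(|k|^{2a-d}e^{-|k|^z|t-s|})$. Let
$\max(a,0)<\alpha'<\alpha$. Since $4\alpha'<d$, the convolution of
$|k|^{2\alpha'-d}$ with itself is $O(|k|^{4\alpha'-d})$. Time increments gain a
small power of $|t-s|$, at the cost of a small power of the frequency. We then
use hypercontractivity, Kolmogorov's criterion and dominated convergence. They
show that $X^\eps$ and
$\mathbb X^\eps=X^\eps\otimes X^\eps-\E[X^\eps\otimes X^\eps]$ converge in
probability, in $C([0,M];\cC^{-\alpha})$ and $C([0,M];\cC^{-2\alpha})$
respectively. The limits do not depend on $\chi$.

Let $\cI f(t)=\int_0^tP_{t-r}\Pi\dv f(r)\,dr$. This operator annihilates
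constants in space, so that
\[
 v^\eps=P_\cdot v_0-\lambda\,\cI\bigl(\mathbb X^\eps+X^\eps\otimes v^\eps
 +v^\eps\otimes X^\eps+v^\eps\otimes v^\eps\bigr)\;.
\]
The products are continuous because $\beta>\alpha$. Since $\beta<z-1-2\alpha$,
the operator $\cI$ maps $C([0,T];\cC^{-2\alpha})$ to $C([0,T];\cC^\beta)$, with a
norm bounded by a positive power of $T$. The contraction principle gives a
maximal solution, which depends continuously on $(X,\mathbb X)$ and can be
continued as long as $\|v\|_\beta$ is bounded. For $\eps>0$, iterating the
smoothing estimate shows that it is smooth in space.

Since $\alpha<\frac12$, the map $\theta\mapsto u\cdot\nabla\theta$ is bounded from
$\cC^{3/2}$ to $\cC^{-\alpha}$. For fixed $\kappa$ and smooth data, the mild form
of~\eqref{eq:scalar} is thus uniquely solvable in $C([0,T];\cC^{3/2})$. Its norm
is controlled by $\sup_t\|u_t\|_{-\alpha}$, and it depends continuously on $u$.
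The energy identity and the Markov property of the solution operator pass to the
limit, and extend to data in $L^2$ by density. The same argument for the backward
equation gives $\fp^\kappa_t$. \qed

\section{Proof of Lemma~\ref{lem:slices}}\label{app:slices}

On frequencies of order $2^j$, the operator $P_r$ has norm $O(e^{-cr2^{jz}})$ on
$L^\infty$. Hence $|P_\cdot f|_{[n]}\lesssim\|f\|_{-n}$ for $n>0$, and
$\nabla^kP_r\Pi\dv$ has norm $O(r^{-(k+1)/z})$ on $L^\infty$.

Split the integral defining $\cI f(r)$ at $r/2$. On the first half, put all
derivatives on the semigroup. On the second half, put only the divergence there,
which gives an integrable singularity since $z>1$. Together with Leibniz' rule,
this yields
\begin{equation}\label{eq:bilinear}
 |\cI f|_{[n+1-z]}\lesssim|f|_{[n]}\quad\text{if } n<z\;,\qquad
 |f\otimes g|_{[n+n']}\lesssim|f|_{[n]}\,|g|_{[n']}\;.
\end{equation}
In particular, if $n+\alpha<z$, then
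\begin{equation}\label{eq:gain}
 |\cI(g\otimes f)|_{[n]}\le h^{\gamma/z}\,|\cI(g\otimes f)|_{[n-\gamma]}
 \lesssim h^{\gamma/z}\,|g|_{[\alpha]}\,|f|_{[n]}\;.
\end{equation}
For small $h$, the equations
\[
 w^\cdot=P_\cdot w-\lambda\cI(w^\cdot\otimes w^\cdot)\;,\qquad
 f^\cdot=P_\cdot f-\lambda\cI(w^\cdot\otimes f^\cdot+f^\cdot\otimes w^\cdot)
\]
are thus solved by contraction, and~\eqref{eq:first} follows. We only use three
values of $n$, so a single $h_0$ suffices.

The field $V^r=\E_\eta D^2w^r[\eta,\eta]$ solves
\[
 V=-\lambda\cI(w^\cdot\otimes V+V\otimes w^\cdot)
 -2\lambda\,\cI\,\E_\eta\bigl[\eta^\cdot\otimes\eta^\cdot
 -P_\cdot\eta\otimes P_\cdot\eta\bigr]\;.
\]
Here we could subtract $\E_\eta[P_r\eta\otimes P_r\eta]$ because it is constant
in space. By~\eqref{eq:first}, the last expectation is bounded in the norm of
index $2m+2\delta-\gamma$, which is less than $z$ by~\eqref{eq:delta}. Its image
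under $\cI$ is therefore bounded in the norm of index $n_2$. Since
$0<n_2<1<z-\alpha$, the first term is absorbed by~\eqref{eq:gain}. This
proves~\eqref{eq:second}. \qed

\section{Proof of Proposition~\ref{prop:normal}}\label{app:normal}

We fix the path $B$, prove bounds that do not depend on it, and average at the
end. For $r\le r'\le h$, write $\ell=r^{1/z}$, $\ell'=(r')^{1/z}$ and
$B_{r,r'}=B_{r'}-B_r$. A power $\ell^{-n}$ is integrable in $r$ near $0$ if and
only if $n<z$. We use the norm
\[
 \|f\|_{(\ell)}=\|f\|_\infty+\ell\,\|\nabla f\|_\infty\;.
\]
It is submultiplicative and increasing in $\ell$, and
$|f_{xy}|\lesssim(|x-y|/\ell)^s\|f\|_{(\ell)}$ for $s\in[0,1]$.

\subsection{Bounds on the shifts}

By~\eqref{eq:first}, $\|\nabla^kw^r\|_\infty\lesssim\ell^{-\alpha-k}$. For $k=1$,
this is integrable in $r$. Gronwall's lemma for the differentiated flow equation
gives
\begin{equation}\label{eq:flow}
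\begin{gathered}
 \sup_x|\varphi_{r,r'}(x)-x-B_{r,r'}|\lesssim(\ell')^{1+\gamma}\;,\qquad
 \|\nabla\varphi_{r,r'}-I\|_\infty\lesssim(\ell')^\gamma\;,\\
 \|\nabla^2\varphi_{r,r'}\|_\infty\lesssim\ell^{\gamma-1}\;,\qquad
 \|\nabla^3\varphi_{r,r'}\|_\infty\lesssim\ell^{\gamma-2}\;.
\end{gathered}
\end{equation}
We choose $h$ so small that all $\|\nabla\varphi_{r,r'}-I\|_\infty\le\omega$. This
gives the first bound in~\eqref{eq:drift}. It also shows that composition with
$\varphi_{r,r'}$ is bounded for the norms $\|\cdot\|_{(\ell)}$. By the mean value
theorem,
\[
 \|g\circ\varphi_{r,r'}-g(\cdot+B_{r,r'})\|_{(\ell')}
 \lesssim(\ell')^{1+\gamma}\|\nabla g\|_{(\ell')}\;.
\]
Combining this with~\eqref{eq:first}, we obtain for $k\in\{0,1\}$
\begin{equation}\label{eq:freeze}
 \bigl\|(\nabla^kf^{r'})\circ\varphi_{r,r'}
 -(\nabla^kP_{r'}f)(\cdot+B_{r,r'})\bigr\|_{(\ell')}
 \lesssim(\ell')^{\gamma-n-k}\|f\|_{-n}\;.
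\end{equation}

\subsection{The noise}

Let $n=m+\delta$, and put
\[
 J_r=\nabla\varphi_{r,h}\circ\varphi_{0,r}\;,\qquad
 E_r=\eta^r\circ\varphi_{0,r}\;,\qquad Z_r=(P_r\eta)(\cdot+B_r)\;.
\]
Then $\Sigma=\E_B\int_0^hJ_rE_r\,dr$ and $Z=\E_B\int_0^hZ_r\,dr$. Since
$J_0=J_r\nabla\varphi_{0,r}$, the bounds~\eqref{eq:flow} give
$\|J_r-J_0\|_\infty\lesssim\ell^\gamma$. They also give
$|(J_r)_{xy}|\lesssim1\wedge\ell^{\gamma-1}|x-y|$. We decompose
\[
 (J_rE_r)_{xy}=J_0(x)(Z_r)_{xy}+(J_r-J_0)(x)(Z_r)_{xy}
 +J_r(x)(E_r-Z_r)_{xy}+(J_r)_{xy}E_r(y)\;.
\]
By~\eqref{eq:first} and~\eqref{eq:freeze}, each of the last three terms is
bounded by a constant times
\[
 \ell^{-n-(1-\gamma)\sigma'}\,|x-y|^{\sigma'}\,\|\eta\|_{-n}\;.
\]
This is integrable in $r$, because $n+\sigma'\le z+2\delta$ and
$\gamma\sigma'\ge\gamma/2>2\delta$.

The first term integrates to $J_0(x)Z^B_{xy}$, where $Z^B=\int_0^hZ_r\,dr$. The
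field $Z^B$ is obtained from $\eta$ by a Fourier multiplier of modulus at most
$|k|^{-z}$. Therefore
\[
 \|Z^B_{xy}\|_\eta^2\le4d\sum_{k\ne0}|k|^{-d-\zeta}\bigl(1\wedge|k|^2|x-y|^2\bigr)
 \le C_0^2\,\rho(|x-y|)^2\;.
\]
We now use $|J_0-I|\le\omega$ and average over $B$. This gives~\eqref{eq:noise}
and the last bound in~\eqref{eq:drift}.

\subsection{The drift}

The term $\E_Bw^h\circ\varphi_{0,h}$ is Lipschitz, with a constant depending on
$M$ and $h$. Differentiating the integral in~\eqref{eq:Sigma} once more gives
\begin{equation}\label{eq:D2}
 D^2\varphi_{0,h}[\eta,\eta]
 =\int_0^h\bigl(\nabla\varphi_{r,h}\,D^2w^r[\eta,\eta]\bigr)\circ\varphi_{0,r}\,dr
 +2\iint_{r<r'<h}K_{r,r'}(\eta,\eta)\circ\varphi_{0,r}\,dr\,dr'\;,
\end{equation}
where
\begin{align*}
 K_{r,r'}(f,g)&=(f^r\cdot\nabla)\bigl[(\nabla\varphi_{r',h}\,g^{r'})
 \circ\varphi_{r,r'}\bigr]\\
 &=\bigl[\nabla\varphi_{r',h}\nabla g^{r'}+\nabla^2\varphi_{r',h}\,g^{r'}\bigr]
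 \circ\varphi_{r,r'}\;\nabla\varphi_{r,r'}\,f^r\;.
\end{align*}
By~\eqref{eq:second} and~\eqref{eq:flow}, the $\E_\eta$-mean of the first
integrand in~\eqref{eq:D2} has $\sigma$-H\"older norm $O(\ell^{-n_2-\sigma})$.
This is integrable, since $z-n_2-\sigma\ge\gamma-3\delta>0$.

For the double integral, we first move some regularity from one factor to the
other. The $e_j$ are eigenfunctions of $\Lambda$, and $K_{r,r'}$ is bilinear.
Hence
\[
 \E_\eta K_{r,r'}(\eta,\eta)=\E_\eta K_{r,r'}(f,g)\;,\qquad
 f=\Lambda^{-3\delta}\eta\;,\quad g=\Lambda^{3\delta}\eta\;.
\]
With $n_-=m-2\delta$ and $n_+=m+4\delta$, we have
$\E_\eta[\|f\|_{-n_-}\|g\|_{-n_+}]\lesssim1$. The leading part of $K_{r,r'}$ is
\[
 K^0_{r,r'}(x)=\nabla\varphi_{r',h}(\varphi_{r,r'}(x))\;
 (\nabla P_{r'}g)(x+B_{r,r'})\;(P_rf)(x)\;.
\]
Its first factor does not depend on $\eta$. The mean of the product of the other
two is a sum of multiples of $\Pi_kk=0$. Thus $\E_\eta K^0_{r,r'}=0$, whatever
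the shift $B_{r,r'}$.

We pass from $K_{r,r'}(f,g)$ to $K^0_{r,r'}$ in four steps:
\begin{itemize}
\item drop the term with $\nabla^2\varphi_{r',h}$, using
$\|\nabla^2\varphi_{r',h}\|_{(\ell')}\lesssim(\ell')^{\gamma-1}$;
\item replace $\nabla\varphi_{r,r'}$ by $I$, using
$\|\nabla\varphi_{r,r'}-I\|_{(\ell)}\lesssim(\ell')^\gamma$;
\item replace $f^r$ by $P_rf$, using~\eqref{eq:first};
\item replace $\nabla g^{r'}\circ\varphi_{r,r'}$ by
$(\nabla P_{r'}g)(\cdot+B_{r,r'})$, using~\eqref{eq:freeze}.
\end{itemize}
Each step gains a factor $(\ell')^\gamma$ over the size
$\ell^{-n_-}(\ell')^{-1-n_+}$ of the leading part. Therefore
\[
 \|\E_\eta K_{r,r'}(\eta,\eta)\|_{(\ell)}\lesssim
 \ell^{-n_-}(\ell')^{\gamma-1-n_+}\;.
\]
The $\sigma$-H\"older norm of the mean of the double integral is thus bounded by
a constant times
\[
 \int_0^h\!\!\int_0^{r'}\ell^{-n_--\sigma}(\ell')^{\gamma-1-n_+}\,dr\,dr'\;.
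\]
The inner integral converges because $n_-+\sigma\le z-\delta$. The outer one
converges because $2z-n_--n_+-\sigma-1+\gamma\ge\gamma-3\delta>0$. Averaging over
$B$ gives the bound on $b$. \qed

\section{Proof of Lemma~\ref{lem:positive}}\label{app:positive}

The covariance of $Z_{xy}$ is
\[
 Q(R)=2\sum_{k\ne0}\frac{1-\cos k\cdot R}{|k|^{d+\zeta}}\,\varpi_k^2\,\Pi_k\;,
 \qquad
 \varpi_k=\chi(\eps|k|)\,\frac{1-e^{-h(|k|^z+\kappa|k|^2)}}{1+\kappa|k|^{2-z}}
 \in[0,1]\;.
\]
We compare it with the Kraichnan covariance
\[
 Q_0(R)=2\int_{\R^d}\frac{1-\cos k\cdot R}{|k|^{d+\zeta}}\,\Pi_k\,dk\;.
\]
Given $\omega$ and $h$, we claim that
\begin{equation}\label{eq:Q}
 |Q(R)-Q_0(R)|\le\omega\,(|R|^\zeta+\kappa)
\end{equation}
for small $|R|$, uniformly in $\eps\le\kappa\le1$.

Both matrices are $O(|R|^\zeta)$. The claim is therefore clear if
$\kappa\ge L|R|^\zeta$, for a large constant $L=L(\omega)$. In the opposite case,
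$\eps/|R|$ and $\kappa|R|^{z-2}$ tend to zero with $|R|$, because $\zeta>1$ and
$z>1$. Hence $\varpi_k\to1$, uniformly for $|k||R|$ in compact subsets of
$(0,\infty)$. In the variable $|R|k$, the expression $|R|^{-\zeta}Q(R)$ is a
Riemann sum for $|R|^{-\zeta}Q_0(R)$. Its tails at $0$ and at $\infty$ are
uniformly small, since $0<\zeta<2$. This proves~\eqref{eq:Q}.

We have $|\tilde R-R|\le\omega|R|$, $\sigma'>\zeta/2$ and $1+\sigma>\zeta$. By
Proposition~\ref{prop:normal} and~\eqref{eq:Q}, there is thus $r_0>0$ such that
for $|R|\le r_0$,
\[
 |A-Q_0(\tilde R)-4\kappa I|+|\tilde R\cdot b_{xy}|
 \le C_1\,\omega\,(|R|^\zeta+\kappa)\;.
\]
Here $C_1$ depends only on $d$ and $\zeta$. Next, use polar coordinates and the
identity
\[
 \int_{S^{d-1}}|k\cdot e|^{\zeta+2}\,dk
 =\frac{1+\zeta}{d+\zeta}\int_{S^{d-1}}|k\cdot e|^\zeta\,dk\;.
\]
They give $e\cdot Q_0(\tilde R)e=c_0|\tilde R|^\zeta$ and
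$\tr Q_0(\tilde R)=(d+\zeta)c_0|\tilde R|^\zeta$, with $c_0>0$. The quantity in
the lemma therefore equals
\[
 p\,(p+d-2+\zeta)\,c_0|\tilde R|^\zeta+4p\,(p+d-2)\,\kappa
 +O(\omega)(|R|^\zeta+\kappa)\;.
\]
The implicit constant depends only on $p$, $d$ and $\zeta$. Both coefficients are
positive under the assumption on $p$, so it suffices to take $\omega$ small. \qed

\end{document}
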